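\documentclass{amsart}
\usepackage{amssymb}

\newcommand\x{\mathcal X}
\newcommand\xlm{\x_{\ell,m}}
\newcommand\y{\mathcal Y}
\newcommand\ray{\mathcal R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\HYP{\mathbb H}
\newcommand\ath{\operatorname{artanh}}
\newcommand\tr{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[The Speed of the Random Walk on Surface Groups]{The Speed of the
Simple Random Walk on Surface Groups and Hyperbolic Tessellations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We give an exact formula for the speed of the simple random walk on
  the regular hyperbolic tessellation with $\ell$ $m$-gons at each
  vertex, for every even $m$. It is the speed on the $\ell$-regular
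  tree, multiplied by a doubly exponentially convergent product over
  the roots of an explicit system of equations. The same product gives
  the generating series of the mean distance from the origin.

  This covers all hyperbolic surface groups with their standard
  generators. In genus $2$, where two decimals were known, the speed is
  $0.74874735077931\dots$
\end{abstract}
\maketitle

\section{Introduction}
Let $\xlm$ be the graph formed by the edges of the tiling of $\HYP^2$ by
regular $m$-gons, $\ell$ of which meet at each vertex. Throughout,
$(\ell-2)(m-2)>4$ and $m$ is even. The standard Cayley graphs of the
hyperbolic surface groups belong to this family: they have $\ell=m=4g$
in orientable genus $g\ge2$, and $\ell=m=2g$ in non-orientable genus
$g\ge3$.

The growth of these graphs is known exactly, by the work of James Cannon
and of William Floyd and Steven Plotnick~\cite{FP}. For the simple random
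walk $(Z_n)$, the literature offers estimates. Laurent Bartholdi and
Tullio Ceccherini-Silberstein~\cite{BC} bounded its spectral radius by
counting tree-like families of loops, and S\'ebastien Gou\"ezel~\cite{Go}
later sharpened such bounds. Our subject is the \emph{speed}, or drift,
$$v_{\ell,m}=\lim_{n\to\infty}\frac{\E|Z_n|}{n},$$
where $|Z_n|$ is the graph distance from $Z_0$ to $Z_n$. On a Cayley graph,
it is the proportion of a long random word that survives when the word is
replaced by a shortest equivalent one.

The speed has been computed in tree-like situations: by Stanley Sawyer
and Tim Steger~\cite{SS} and by Tatiana Nagnibeda and Wolfgang
Woess~\cite{NW} on trees, and by Jean Mairesse and Fr\'ed\'eric
Math\'eus~\cite{MM} and Lorenz Gilch~\cite{Gi} on free products. These
computations rest on finite cuts, which $\xlm$ does not have. For surface
groups, Peter Ha\"\i ssinsky, Pierre Mathieu and Sebastian
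M\"uller~\cite{HMM} proved a central limit theorem and the analyticity of
the speed in the step distribution. Gou\"ezel, Math\'eus and Fran\c cois
Maucourant~\cite[Example~2.3]{GMM} obtained, in genus $2$,
$$0.747753281\le v_{8,8}\le0.749368278.$$
See~\cite[\S5.2]{Mo} for a recent discussion of general $\xlm$. We know of
no earlier exact computation of the speed of a simple random walk on a
one-ended hyperbolic group.

Our formula involves the following system. Its unknowns form a sequence
$$1>w_0>p_1>w_1>p_2>w_2>\cdots\longrightarrow0,$$
to which we attach the function
\begin{equation}\label{eq:F}
  F(w)=\lim_{N\to\infty}\prod_{i=0}^{2N}
  \left(\frac{w_i-w}{1-w_iw}\right)^{(-1)^i}.
\end{equation}
We call the sequence a \emph{solution with parameter $\kappa$} if
\begin{gather}
  |F(p_j)|=F(-p_j)=\begin{cases}p_j^{2/m}&\text{for odd }j,\\
    p_j^{1-2/\ell}&\text{for even }j,\end{cases}\label{eq:system}\\
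  \sum_{i\ge0}(-1)^i\frac{w_i}{1+w_i}=\kappa.\label{eq:kappa}
\end{gather}
The interval $(w_{2n-1},w_{2n-2})$ contains exactly one point $q_n$ with
$F(q_n)=1$. We put
$$\Pi=\prod_{n\ge1}\left(\frac{1-p_{2n-1}}{1+p_{2n-1}}\cdot
  \frac{1-q_n}{1+q_n}\right)^2.$$

\begin{thm}\label{thm:speed}
  There is a solution with parameter $1/\ell$ for which
  $$v_{\ell,m}=\frac{\ell-2}{\ell}\;\Pi.$$
  If $\ell,m\ge6$, and in particular for every hyperbolic surface group,
  it is the only solution with this parameter.
\end{thm}

The factor $(\ell-2)/\ell$ is the speed on the tree, so $\Pi$ measures the
entire effect of the relations. Every solution satisfies
$p_{j+2}\le p_j^{(\ell-2)(m-2)/4}$, and the product converges very fast.
In genus $2$ its first factor suffices to give
$$v_{8,8}=0.74874735077931\dots$$
Other values of the parameter describe the walk at finite times.

\begin{thm}\label{thm:series}
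  For each $\kappa\in(0,1/\ell)$ there is a solution with parameter
  $\kappa$ for which
  $$\sum_{n\ge0}\E|Z_n|\,X^n=\frac{X}{(1-X)^2}\,(1-2\kappa)\,\Pi,$$
  where
  $$X=\frac{\ell(\kappa'+\kappa)}{2+\ell(\kappa'-\kappa)},\qquad
    \kappa'=\sum_{i\ge0}(-1)^i\frac{w_i}{1-w_i}.$$
  As $\kappa$ increases, $X$ increases from $0$ to $1$. The solution is
  unique if $\ell,m\ge6$, and for all $\ell,m$ if $\kappa$ is small enough.
\end{thm}

A power series is determined by its values near $0$. So the system
determines every $\E|Z_n|$, and with them the speed, also when $\ell\le5$
or $m=4$.

The proof counts paths by the angle they sweep around a cell, a vertex
or an edge. Each count is governed by a compact positive operator. This
is a one-particle form of Rodney Baxter's corner transfer
matrix~\cite{Ba}, which has been used numerically on hyperbolic
lattices~\cite{UKGN}. The closest exact results are Euclidean: Timothy
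Budd~\cite{Bu} diagonalized such operators on the square lattice by means
of elliptic functions, and Andrew Elvey Price~\cite{EP} treated other
lattices. Here we show that the three counts constrain one another, and
the constraint is~\eqref{eq:system}. We then express the speed through
two Fredholm determinants, whose zeros are read off from $F$.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:wind}
derives the system, and Section~\ref{sec:speed} the product formula.
Uniqueness and the case of genus $2$ are treated in
Section~\ref{sec:unique}.

\section{Preliminaries}\label{sec:prelim}
\subsection{The Green function}
We draw $\x=\xlm$ in $\HYP^2$ with geodesic edges, and fix an edge
$e=\{x,x'\}$. The graph is non-amenable~\cite{HJL}, so its adjacency
operator $A$ has norm less than $\ell$~\cite[\S10]{Wo}. Fix a real number
$z\ge\ell$ and put $G=(z-A)^{-1}$. Then $G(y,y')$ is the sum of
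$z^{-|\gamma|-1}$ over the paths $\gamma$ from $y$ to $y'$. It decays
exponentially with $d(y,y')$, uniformly in $z$. Set
$$\kappa=G(x,x)-G(x,x'),\qquad\kappa'=G(x,x)+G(x,x').$$
The equation $(z-A)G=1$ at $x$ reads
\begin{equation}\label{eq:z}
  z(\kappa'+\kappa)=2+\ell(\kappa'-\kappa).
\end{equation}
Since $2\kappa=(G(\delta_x-\delta_{x'})\,|\,\delta_x-\delta_{x'})$, the
number $\kappa$ decreases continuously and strictly from $1/\ell$ to $0$
as $z$ goes from $\ell$ to $\infty$.

\subsection{Subdivision}
A \emph{mirror} is the axis of a reflection preserving $\x$. Let $\y$ be
the graph obtained by adding a vertex at the midpoint of each edge. A
path in $\y$ cannot cross a mirror without visiting a vertex on it.

Let $Q$ be the operator on $\ell^2(\y)$ with diagonal entries $z+\ell$ at
the vertices of $\x$ and $4$ at the midpoints, and with entries $-2$ on
the edges. To \emph{eliminate} a set of vertices is to take the Schur
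complement on the remaining ones. Eliminating the midpoints turns $Q$
into $z-A$. Hence $Q$ is positive and invertible, and $Q^{-1}$ extends $G$
and decays exponentially. Its entries are sums over paths in $\y$, with
weights $2^{|\gamma|}/\prod_iQ(\gamma_i,\gamma_i)$.

We shall also use these weights on covers $\mathcal Z$ of induced
subgraphs of $\y$. Passing to a subgraph or a cover does not increase the
spectral radius of a symmetric non-negative kernel. So the resulting
Green function $G_{\mathcal Z}$ is again bounded, positive and invertible.

\subsection{Reflection positivity}
Give $\ell^2(\mathcal Z)$ the equivalent scalar product
$\langle\phi,\psi\rangle=(G_{\mathcal Z}\phi\,|\,\psi)$. Let $\pi_R$ be the
orthogonal projection, for this scalar product, on the functions
supported in a set $R$. The next lemma is standard; compare~\cite{FILS}.

\begin{lem}\label{lem:rp}
  Suppose that every path from $U$ to $U'$ meets $R$. Then
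  $\pi_U\pi_{U'}=\pi_U\pi_R\pi_{U'}$. If moreover $U'=\sigma U$, for a
  weight-preserving automorphism $\sigma$ fixing $R$ pointwise, then
  $\langle\phi,\sigma\phi\rangle\ge0$ for all $\phi$ supported in $U$.
\end{lem}
\begin{proof}
  Cut paths at their first visit to $R$. This shows that $\pi_R\delta_y$
  is the weighted distribution of the first entrance in $R$ from $y$, and
  that $\langle\delta_y,\delta_{y'}\rangle=\langle\pi_R\delta_y,\delta_{y'}\rangle$
  for $y\in U$, $y'\in U'$. The first claim follows. Since
  $\pi_R\sigma=\pi_R$, we get
  $\langle\phi,\sigma\phi\rangle=\langle\pi_R\phi,\pi_R\phi\rangle$.
\end{proof}

\subsection{Pick functions}\label{subs:pick}
By a \emph{Pick function} we mean a meromorphic function on
$\C\setminus\{0\}$ that is real on the real axis and maps the upper
half-plane into itself. Its zeros and poles are real and simple, and it
increases strictly between poles. Two Pick functions with the same sign
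almost everywhere on the real axis are proportional, because their
arguments are bounded harmonic functions with equal boundary values.

For any sequence $1>w_0>w_1>\cdots\to0$, the product~\eqref{eq:F}
converges on $\C\setminus\{0\}$, as $\sum(w_{2n-1}-w_{2n})<1$. The zeros
and poles of the partial products interlace, so $-F$ is a Pick function.
In particular $F$ decreases from $+\infty$ to $0$ on
$(w_{2n-1},w_{2n-2})$, which justifies the definition of $q_n$.

We write $\omega=\omega(w)=w+w^{-1}$, and note that
\begin{equation}\label{eq:omega}
  \frac{\omega-2}{\omega+2}=\left(\frac{1-w}{1+w}\right)^2.
\end{equation}

\section{Winding Computations}\label{sec:wind}
\subsection{Paths around a centre of symmetry}
Consider one of the following three triples $(o,y,n)$:
\begin{itemize}
\item $o$ is the midpoint of $e$, with $y=x$ and $n=2$;
\item $o$ is the centre of the cell on the left of the step $x\to x'$,
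  with $y=x$ and $n=m$;
\item $o=x$, with $y=x'$ and $n=\ell$.
\end{itemize}
For $k\in\Z$, take the total weight of the paths in $\y\setminus\{o\}$
that start at $y$, sweep the angle $2\pi k/n$ around $o$, and end at the
image of $y$ under the rotation by that angle. We denote it by $E_k$,
$C_k$ and $V_k$ respectively. By eliminating midpoints, $C_k$ and $V_k$
may be computed in $\x$ and in $\x\setminus\{x\}$, with the weights
$z^{-|\gamma|-1}$.

\begin{lem}\label{lem:ctm}
  Each of the three sequences has the form $\sum_r\mu_r\,r^{|k|}$. Here $r$
  runs over a subset of $[0,1)$ that can accumulate only at $0$, the
  $\mu_r$ are positive and summable, and $0^0=1$.
\end{lem}
\begin{proof}
  Let $\mathcal Z$ be the lift of $\y\setminus\{o\}$ to the universal
  cover of $\HYP^2\setminus\{o\}$, and let $\rho$ be the lifted rotation by
  $2\pi/n$. The sequence is $\langle\delta_y,\rho^k\delta_y\rangle$, which is
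  even in $k$. For $t\in\frac12\Z$, let $\ray_t$ be the set of vertices on
  the ray from $o$ at angle $2\pi t/n$ from $y$. These rays lie on mirrors,
  so $\ray_t$ separates $\ray_s$ from $\ray_u$ when $s\le t\le u$.

  Consider the operator $\pi_{\ray_0}\rho$ on the functions supported in
  $\ray_0$. By Lemma~\ref{lem:rp}, its $k$th power is $\pi_{\ray_0}\rho^k$.
  On $\ray_0$, the rotation $\rho$ agrees with the reflection in
  $\ray_{1/2}$, so the operator is positive by the same lemma. Its
  sesquilinear form has the matrix $G_{\mathcal Z}(y',\rho y'')$, with
  $y',y''\in\ray_0$. Distinct rays in $\HYP^2$ diverge linearly, so these
  entries decay exponentially in $d(o,y')+d(o,y'')$. Thus the operator is
  compact.

  The spectral theorem now gives the stated form. The sequence is
  summable, its sum being a sum of $n$ values of a Green function, so
  every $r$ is less than $1$.
\end{proof}

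The data $r,\mu_r$ depend on the triple; the context will show which is
meant.

\subsection{Around an edge}
An \emph{excursion} is a path $\gamma$ in $\x$ of length at least $2$ that
meets $\{x,x'\}$ exactly at its two ends. It sweeps an angle
$k(\gamma)\pi$ around the midpoint of $e$, and $k(\gamma)$ is even if and
only if $\gamma$ is closed. For $|w|=1$ put
$$M(w)=z-\sum_{\text{excursions $\gamma$ from }x}z^{1-|\gamma|}\,w^{k(\gamma)},
  \qquad\Gamma(w)=\sum_{k\in\Z}E_kw^k.$$
Excursions from $x'$ give the same sum. Both functions are invariant
under $w\mapsto1/w$. We write $M_0,\Gamma_0$ for their even parts and
$M_1,\Gamma_1$ for their odd parts.

In the cover that defines $E_k$, eliminate all vertices but the lifts of
$x$ and $x'$. What remains is the convolution on $\Z$ with symbol $M+1$;
the term $1$ is due to the missing midpoint. With Lemma~\ref{lem:ctm},
this gives
\begin{equation}\label{eq:Gamma}
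  \frac1{M+1}=\Gamma=\sum_r\mu_r\,\frac{1-r^2}{1+r^2-r\omega}.
\end{equation}
Thus $\Gamma$ and $M$ extend meromorphically to $\C\setminus\{0\}$. Define
$$S=1-2\Gamma,\qquad\Sigma=\frac{1+w}{1-w}\,S,\qquad
  F=\frac{1-\Sigma}{1+\Sigma}=\frac{1-wM}{M-w}.$$
We shall see that this $F$ has the form~\eqref{eq:F}.

\subsection{Around a cell and a vertex}
Write $F_\pm=F(\pm w)$.

\begin{lem}\label{lem:identities}
  With the data of the cell, we have on $\C\setminus\{0\}$
  \begin{align}
    \sum_r\mu_r\left(\frac1{1-r^mw^2}+\frac{r^m}{w^2-r^m}\right)
      &=\frac{M_0}{D}=\frac{w}{1-w^2}\cdot\frac{F_-+F_+}{F_--F_+},
      \label{eq:c0}\\
    \sum_r\mu_r\left(\frac{rw}{1-r^mw^2}+\frac{r^{m-1}w}{w^2-r^m}\right)
      &=\frac{w-M_1}{D}=\frac{w}{1-w^2}\left(\frac{2w}{F_--F_+}-1\right),
      \label{eq:c1}
  \end{align}
  where $D=M_0^2-(M_1-w)(M_1-w^{-1})$. With the data of the vertex,
  \begin{align}
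    \sum_r\mu_r\left(\frac1{1-r^\ell w^2}+\frac{r^\ell}{w^2-r^\ell}\right)
      &=\frac1{M_0},\label{eq:v0}\\
    \sum_r\mu_r\,\frac{r-r^\ell}{1-r}
      \left(\frac{w}{1-r^\ell w^2}+\frac{w}{w^2-r^\ell}\right)
      &=-\frac{M_1}{M_0}.\label{eq:v1}
  \end{align}
  Moreover $S(-1)=1-2\kappa$ and $S(1)=1/(1+2\kappa')$.
\end{lem}
\begin{proof}
  It suffices to take $|w|=1$. A path in $\x$ with ends in $\{x,x'\}$ is a
  succession of excursions and steps along $e$. Extend $k$ additively,
  with the value $1$ on the step $x\to x'$ and $-1$ on its inverse. A closed
  path then winds $k/2$ times around the cell on the left of $x\to x'$.
  Hence $\bigl(\sum_nC_{nm}w^{2n},\ \sum_nC_{nm+1}w^{2n+1}\bigr)$ is the first
  row of
  \begin{equation}\label{eq:matrix}
    \begin{pmatrix}M_0&M_1-w\\M_1-w^{-1}&M_0\end{pmatrix}^{-1}.
  \end{equation}
  Summing geometric series gives the first equalities in~\eqref{eq:c0}
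  and~\eqref{eq:c1}. For the second ones, substitute
  $M(\pm w)=(1\pm wF_\pm)/(F_\pm\pm w)$. With
  $N=2(F_++w)(F_--w)/(1-w^2)$, one finds
  $$NM_0=F_-+F_+,\quad N(w-M_1)=2w-F_-+F_+,\quad ND=(w^{-1}-w)(F_--F_+).$$

  At $w=1$, the matrix~\eqref{eq:matrix} is the restriction of $G$ to
  $\{x,x'\}$. Its eigenvalues are $\kappa=1/(M(-1)+1)$ and
  $\kappa'=1/(M(1)-1)$, whence the values $S(\pm1)$.

  A closed path in $\x\setminus\{x\}$ winds equally around $x$ and around
  the midpoint of $e$. So $\sum_nV_{n\ell}w^{2n}=1/M_0$, which
  is~\eqref{eq:v0}. Now take a path counted by $V_k$, with $\ell\nmid k$,
  and append a last step to $x$. The result consists of closed excursions
  at $x'$, followed by one excursion from $x'$ to $x$. Its angles around
  $x$ and around the midpoint of $e$ cross the multiples of $2\pi$ at the
  same moments. Hence the latter angle ends at
  $(2\lfloor k/\ell\rfloor+1)\pi$, and
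  $$\sum_{\ell\nmid k}V_k\,w^{2\lfloor k/\ell\rfloor+1}=-M_1/M_0.$$
  This is~\eqref{eq:v1}.
\end{proof}

\subsection{The system of equations}
\begin{lem}\label{lem:infinite}
  The function $\Gamma$ has infinitely many poles $r_1>r_2>\cdots$ in
  $(0,1)$.
\end{lem}
\begin{proof}
  Otherwise $M$ is rational. By~\eqref{eq:c0} and~\eqref{eq:v0}, all the
  sums in Lemma~\ref{lem:identities} are then finite, so~\eqref{eq:c1}
  and~\eqref{eq:v1} tend to $0$ as $w\to\infty$.

  If $r=0$ occurs in~\eqref{eq:Gamma}, then $M$ is bounded at infinity. So
  $M_1=O(1/w)$, $D$ is bounded, and~\eqref{eq:c1} tends to $\infty$. If
  $r=0$ does not occur, then $M$ has a simple pole at infinity. So $M_0$ is
  bounded, $M_1\to\infty$, and~\eqref{eq:v1} tends to $\infty$. Both cases
  are contradictory.
\end{proof}

\begin{prop}\label{prop:system}
  The function $F$ is the product~\eqref{eq:F} attached to a solution with
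  parameter $\kappa$, and $\kappa'=\sum(-1)^iw_i/(1-w_i)$. In $(0,1)$, the
  zeros of $S$ are the $q_n$, and those of $\Sigma(w)-\Sigma(-w)$ are the
  $p_{2n-1}$.
\end{prop}
\begin{proof}
  From~\eqref{eq:Gamma} we get
  $$\Sigma(w)=S(1)\,\frac{1+w}{1-w}+\sum_r2\mu_r\,\frac{r(1+r)}{1-r}
    \left(\frac1{r-w}+\frac w{1-rw}\right).$$
  As $S(1)>0$, this is a Pick function, and so is $-F$. Between
  consecutive poles, $\Sigma$ increases from $-\infty$ to $+\infty$. Its
  values $1,0,-1$, at which $F=0,1,\infty$, are therefore taken at points
  $$1>w_0>q_1>w_1>r_1>w_2>q_2>w_3>r_2>\cdots,$$
  with $\Sigma(w_i)=(-1)^i$ and $\Sigma(q_n)=0$. On $(-1,0)$ we have
  $0<\Sigma<1$, since $\Sigma(-1)=0$ and $\Gamma>0$ there. So $0<F<1$ on this
  interval. Finally $F(1/w)=1/F(w)$. Thus $F$ has the same sign on the
  real axis as the product~\eqref{eq:F}. Both equal $1$ at $-1$, and they
  coincide by Subsection~\ref{subs:pick}.

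  By the definition of $F$, its logarithmic derivative is $-S(-1)$ at $-1$
  and $1/S(1)$ at $1$. Computing these from~\eqref{eq:F}
  gives~\eqref{eq:kappa} and the formula for $\kappa'$.

  On $(w_j,w_{j-1})$ the function $|F|$ takes all positive values, and
  $F(-w)$ stays in a compact part of $(0,1)$. So this interval contains a
  point $p_j$ with $|F(p_j)|=F(-p_j)$. The sign of $F(p_j)$ is
  $(-1)^{j-1}$. Since $\Sigma(w)-\Sigma(-w)$ increases between consecutive
  poles, its only zeros in $(0,1)$ are the $p_j$ with $j$ odd.

  Let $j$ be odd and $p=p_j$. Then~\eqref{eq:c0} has a pole at $p$, so
  $p^2=r^m$ for some $r$ in the data of the cell. The quotient
  of~\eqref{eq:c1} by~\eqref{eq:c0} at $p$ equals $p/r$ on the left, and
  $p/F(-p)$ on the right. Hence $F(-p)=r=p^{2/m}$.

  Let $j$ be even and $p=p_j$. The value $M(-p)$ is finite because
  $\Gamma(-p)>0$, and $F(p)=-F(-p)$ gives $M(p)=-M(-p)$. So~\eqref{eq:v0}
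  has a pole at $p$, and $p^2=r^\ell$ for some $r$ in the data of the
  vertex. The quotient of~\eqref{eq:v1} by~\eqref{eq:v0} at $p$ gives
  $$\frac{r-p^2}{p(1-r)}=M(-p)=\frac{1-pF(-p)}{F(-p)-p}.$$
  Hence $F(-p)=p/r=p^{1-2/\ell}$.
\end{proof}

\section{The Speed of the Simple Random Walk}\label{sec:speed}
\subsection{Walls}
We now use that $m$ is even. Let $W$ be the perpendicular bisector of
$e$. This mirror crosses each cell on its way through the midpoints of
two opposite edges. So it meets $\x$ exactly at the midpoints $c_j$ of a
sequence of edges $\{x_j,x'_j\}$, $j\in\Z$. We take $x_0=x$, all $x_j$ on
the same side of $W$, and the cell of Section~\ref{sec:wind} between
$c_{-1}$ and $c_0$. The perpendiculars to $W$ at the $c_j$ and at the
centres of cells are mirrors too.

By the reflection principle,
$$T_{j-k}=G(x_j,x_k)-G(x_j,x'_k)$$
is the Green function of $\y\setminus W$ between $x_j$ and $x_k$. The
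sequence $T$ is even and decays exponentially. Let $\Lambda$ be the
convolution on $\ell^2(\Z)$ with symbol
$$\Lambda(s)=1-2\sum_{j\in\Z}T_js^j.$$
Eliminating the vertices outside $W$ turns $Q$ into $4\Lambda$. So the
symbol is analytic and positive on the unit circle.

\begin{lem}\label{lem:wall}
  For $z>\ell$ and $X=\ell/z$ we have
  $\sum_n\E|Z_n|\,X^n=X(1-X)^{-2}\Lambda(1)$. For $z=\ell$ we have
  $v_{\ell,m}=\Lambda(1)$.
\end{lem}
\begin{proof}
  Let $\varepsilon$ be $1$ on the side of $x$ and $-1$ on the other side. A
  geodesic from $x'$ to a vertex $y$ with $\varepsilon(y)=1$ crosses $W$.
  Reflecting its initial part gives a path from $x$ to $y$ with one edge
  fewer. Thus $d(x',y)-d(x,y)=\varepsilon(y)$ for all $y$. Conditioning on
  the first step, and using that all oriented edges are equivalent, we get
  $$\E|Z_{n+1}|-\E|Z_n|=\ell^{-n}(A^n\varepsilon)(x).$$
  Hence $X^{-1}(1-X)^2\sum_n\E|Z_n|X^n=(z-\ell)(G\varepsilon)(x)$. Now
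  $$(z-A)\varepsilon=(z-\ell)\varepsilon+2\sum_j(\delta_{x_j}-\delta_{x'_j}),$$
  and $G$ inverts $z-A$ on bounded functions when $z>\ell$. So
  $(z-\ell)(G\varepsilon)(x)=\Lambda(1)$. The second claim follows on
  letting $z$ decrease to $\ell$.
\end{proof}

\subsection{Two Hankel operators}
On sequences indexed by $j,k\ge0$, consider the matrices
$$P=(\delta_{jk}-2T_{j-k}),\qquad H_1=(T_{j+k+1}),\qquad H_2=(T_{j+k+2}).$$
The operator $P$ is a compression of $\Lambda$, so it is positive and
invertible. The operators $H_1$ and $H_2$ are of trace class. They are
positive by Lemma~\ref{lem:rp}, applied in $\y\setminus W$ to the
reflections $x_j\mapsto x_{-1-j}$ and $x_j\mapsto x_{-j}$. Put
$$K_i=P^{-1/2}H_iP^{-1/2}\qquad(i=1,2).$$
Since $P-2H_i$ is also a compression of $\Lambda$, we have $\|K_i\|<1/2$.

The next lemma belongs to the theory of Toeplitz plus Hankel
determinants; compare Estelle Basor and Torsten Ehrhardt~\cite{BE}. We
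write $\Lambda^{-1}_{00}$ for the diagonal entry of $\Lambda^{-1}$.

\begin{lem}\label{lem:det}
  $\displaystyle\Lambda(1)=\frac1{\Lambda^{-1}_{00}}\cdot
  \frac{\det(1-2K_1)}{\det(1+2K_1)}\cdot\frac{\det(1-2K_2)}{\det(1+2K_2)}$.
\end{lem}
\begin{proof}
  If two bounded operators $B^\pm$ differ by an operator of trace class,
  then $\det(e^{B^+}e^{-B^-})=\exp\tr(B^+-B^-)$. To see this, differentiate
  $\log\det(e^{tB^+}e^{-tB^-})$ in $t$. Let $B=\log\Lambda$. It is a
  convolution with even, exponentially decaying coefficients $\beta_j$.

  Restrict $B$ to the sequences that are even, or odd, under
  $j\mapsto-1-j$. This gives $B^\pm=(\beta_{j-k}\pm\beta_{j+k+1})_{j,k\ge0}$,
  and $e^{B^\pm}=P\mp2H_1$. Hence
  $$\frac{\det(1-2K_1)}{\det(1+2K_1)}=\exp\sum_{j\in2\Z+1}\beta_j
    =\sqrt{\Lambda(1)/\Lambda(-1)}.$$

  Do the same for $j\mapsto-j$, in the bases formed by $\delta_0$ and the
  $(\delta_j\pm\delta_{-j})/\sqrt2$, $j\ge1$. Extend the odd part $B^-$ by
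  zero at the index $0$. Then $e^{-B^-}=1\oplus(P+2H_2)^{-1}$. The block of
  $e^{B^+}$ on the indices $j\ge1$ is $P-2H_2$, and the Schur complement of
  this block is $1/\Lambda^{-1}_{00}$. Hence
  $$\frac1{\Lambda^{-1}_{00}}\cdot\frac{\det(1-2K_2)}{\det(1+2K_2)}
    =\exp\sum_{j\in2\Z}\beta_j=\sqrt{\Lambda(1)\Lambda(-1)}.$$
  Multiply the two identities.
\end{proof}

The argument below is familiar in the spectral theory of Hankel
operators; compare~\cite{MPT}.

\begin{lem}\label{lem:cyclic}
  If $H_1\phi=\lambda P\phi$ with $\lambda>0$ and $\phi_0=0$, then $\phi=0$.
\end{lem}
\begin{proof}
  Put $\psi_j=\phi_{j+1}$. Then $H_2\psi=H_1\phi=\lambda P\phi$, and
  $$(H_2\phi)_j=(H_1\phi)_{j+1}=\lambda(P\phi)_{j+1}=\lambda(P\psi)_j.$$
  So $(H_2+\lambda P)(\phi-\psi)=0$. By positivity $\phi=\psi$, and $\phi$
  is constant.
\end{proof}

\begin{prop}\label{prop:eigen}
  The non-zero eigenvalues of $K_1$ are the $1/\omega(p_{2n-1})$, and those
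  of $K_2$ are the $1/\omega(r_n)$. All of them are simple. Moreover
  $1/\Lambda^{-1}_{00}=S(1)$.
\end{prop}
\begin{proof}
  Let $w=e^{i\vartheta}$. Multiply the entry of $Q$ on each oriented edge
  by $e^{i\vartheta\varphi/\pi}$, where $\varphi$ is the angle that the edge
  sweeps around the centre of the cell between $c_{-1}$ and $c_0$. The
  resulting operator $Q_w$ is still positive and invertible. We compute
  $Q_w^{-1}(c_0,c_0)$ in two ways.

  First eliminate every vertex but $c_0$. A path leaves $c_0$ through $x$
  or $x'$, and returns through $x$ or $x'$. Counting windings as in
  Lemma~\ref{lem:identities}, the four cases contribute $4\Gamma_0$,
  $4\Gamma_0$, $4w\Gamma_1$ and $4w^{-1}\Gamma_1$. So
  $4Q_w^{-1}(c_0,c_0)=1/\Delta(w)$, where
  $$\Delta(w)=1-2\Gamma_0-\omega\Gamma_1
    =\frac{1-w^2}{4w}\bigl(\Sigma(w)-\Sigma(-w)\bigr).$$
  In particular $1/\Lambda^{-1}_{00}=\Delta(1)=S(1)$. In $(0,1)$, the zeros
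  of $\Delta$ are the $p_{2n-1}$ and its poles are the $r_n$, all simple.

  Now eliminate instead the vertices outside $W$. A path from $c_j$ to
  $c_k$ within a half-plane sweeps the angle $0$ if $j,k$ are both negative
  or both non-negative. Otherwise it sweeps $\pi$ in one half-plane and
  $-\pi$ in the other. So we obtain $4\Lambda_w$, with
  $$\Lambda_w=\begin{pmatrix}P&-\omega H_1\\-\omega H_1&P\end{pmatrix}.$$
  Deleting the row and column of $c_0$ gives the same matrix with $H_2$ in
  place of $H_1$. Put $\xi=P^{-1/2}\delta_0$. Direct inversion, and then
  Cramer's rule with determinants taken relative to $\omega=0$, give
  $$\frac1{\Delta(w)}=\bigl((1-\omega^2K_1^2)^{-1}\xi\,\big|\,\xi\bigr)
    =\|\xi\|^2\,\frac{\det(1-\omega^2K_2^2)}{\det(1-\omega^2K_1^2)}.$$
  These identities extend to all $w\neq0$.

  By Lemma~\ref{lem:cyclic}, each non-zero eigenvalue $\lambda$ of $K_1$ is
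  simple, and its eigenvector is not orthogonal to $\xi$. So the poles of
  the middle expression with $\omega>2$ are exactly the points
  $\omega=1/\lambda$. This proves the claim for $K_1$. The zeros of
  $\det(1-\omega^2K_2^2)$ with $\omega>2$ are then the poles of $\Delta$,
  which proves the claim for $K_2$.
\end{proof}

\subsection{The product formula}
By Lemma~\ref{lem:det}, Proposition~\ref{prop:eigen} and~\eqref{eq:omega},
$$\Lambda(1)=S(1)\prod_{n\ge1}\left(\frac{1-p_{2n-1}}{1+p_{2n-1}}\cdot
  \frac{1-r_n}{1+r_n}\right)^2.$$
By~\eqref{eq:Gamma}, $-S$ is a Pick function of the variable $\omega$. It
is negative for $\omega\le2$, its zeros are the $\omega(q_n)$, and its
poles are the $\omega(r_n)$. By Subsection~\ref{subs:pick}, $S$ is
proportional to $\prod_n\frac{1-\omega/\omega(q_n)}{1-\omega/\omega(r_n)}$.
Comparing the values at $w=\pm1$, we find
$$S(1)\prod_{n\ge1}\left(\frac{1-r_n}{1+r_n}\right)^2
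 =S(-1)\prod_{n\ge1}\left(\frac{1-q_n}{1+q_n}\right)^2.$$
Since $S(-1)=1-2\kappa$, we have shown:

\begin{prop}\label{prop:product}
  For every $z\ge\ell$, the solution of Proposition~\ref{prop:system}
  satisfies $\Lambda(1)=(1-2\kappa)\,\Pi$.
\end{prop}

Together with Lemma~\ref{lem:wall} and~\eqref{eq:z}, this proves
Theorems~\ref{thm:speed} and~\ref{thm:series}, except for uniqueness.

\section{Estimates for the Roots}\label{sec:unique}
\subsection{A priori estimates}
Take any solution with parameter $\kappa\le1/\ell$. Put $k_j=m-2$ for odd
$j$ and $k_j=\ell-2$ for even $j$, so that $k_jk_{j+1}>4$. Set
\begin{gather*}
  s_i=-\log w_i,\qquad u_j=-\log p_j,\qquad d_j=u_j-s_{j-1},\qquad
  d'_j=s_j-u_j,\\
  \theta_j=\frac{2u_j}{k_j+2},\qquad t_j=s_{j-1}-s_{j-2}+\dots\pm s_0,
  \qquad b_j=t_j-\theta_j,
\end{gather*}
with $t_0=\theta_0=b_0=0$. Thus $s_j=t_j+t_{j+1}$. We have
$$-\log\left|\frac{w_i\pm p_j}{1\pm w_ip_j}\right|=\min(s_i,u_j)\mp h^\pm_{ij},
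  \qquad h^\pm_{ij}=\pm\log\frac{1\pm e^{-|u_j-s_i|}}{1\pm e^{-u_j-s_i}}.$$
Split the alternating sums to the left and right of $u_j$:
$$L^\pm_j=h^\pm_{j-1,j}-h^\pm_{j-2,j}+\cdots,\qquad
  R^\pm_j=h^\pm_{j,j}-h^\pm_{j+1,j}+\cdots.$$
For both parities of $j$, the equations~\eqref{eq:system} become
\begin{equation}\label{eq:log}
  b_j=L^+_j-R^+_j=R^-_j-L^-_j.
\end{equation}
Call the sequence \emph{sparse} if $|e^{-2s_0}|\le1/20$ and
$|e^{-2d_j}|,|e^{-2d'_j}|\le1/100$ for all $j$.

\begin{lem}\label{lem:apriori}
  Every solution satisfies $\theta_{j+1}\ge k_j\theta_j/2$, and hence
  $p_{j+2}\le p_j^{(\ell-2)(m-2)/4}$. If $\ell,m\ge6$, or if $\kappa$ is
  small enough, every solution is sparse.
\end{lem}
\begin{proof}
  Consider
  $$f(u)=-\log F(-e^{-u})=\lim_{N\to\infty}\sum_{i=0}^{2N}(-1)^i\,
    2\ath\left(\tanh\frac{s_i}2\tanh\frac u2\right).$$
  Apart from the signs, the terms have the derivatives
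  $\sinh s_i/(\cosh s_i+\cosh u)$, which lie in $(0,1)$ and increase with
  $i$. So $f(u)$ and $u-f(u)$ are both non-decreasing. At $u_j$ they take
  the values $\theta_j$ and $k_j\theta_j/2$, in an order that alternates
  with $j$. This proves the first claim. Note that it implies
  $\theta_j\ge\theta_1$.

  We use Szeg\H o's inequality: if $\Psi$ is convex and
  $0\le y_0\le\dots\le y_{2N}$, then
  $\sum(-1)^i\Psi(y_i)\ge\Psi\bigl(\sum(-1)^iy_i\bigr)$. It follows by
  induction, since the increments of $\Psi$ increase. By~\eqref{eq:kappa},
  the alternating sums of the $\tanh(s_i/2)$ up to $2N$ tend to
  $1-2\kappa$. Applying the inequality to $f(u_1)=\theta_1$, we get
  $$\tanh(\theta_1/2)\ge(1-2\kappa)\tanh(m\theta_1/4).$$
  As $m\ge4$, this gives $\tanh^2(\theta_1/2)\ge1-4\kappa$, so
  $\theta_1\to\infty$ as $\kappa\to0$. If $\ell,m\ge6$, it gives
  $\tanh^2(\theta_1/2)\ge3/7$, so $\theta_1>1.566$.

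  The $h^\pm_{ij}$ are positive, and decrease as $s_i$ moves away from
  $u_j$ on either side. So each of $L^\pm_j,R^\pm_j$ lies between $0$ and
  its first term, and~\eqref{eq:log} yields
  \begin{equation}\label{eq:b}
    |b_j|\le\log2,\qquad\log(1-e^{-d_j})\le b_j\le\log(1+e^{-d_j}).
  \end{equation}
  We also have $s_0=\theta_1+b_1$ and
  $$d_j=\frac{k_j}2\theta_j-\theta_{j-1}-b_j-b_{j-1}
    \ge\left(\frac{k_j}2-\frac2{k_{j-1}}\right)\theta_j-2\log2.$$
  Hence $s_0$ and $d=\inf d_j$ tend to infinity as $\kappa\to0$. If
  $\ell,m\ge6$, then $\theta_j>3.13$ and $d_j>3$ for $j\ge2$. Moreover
  $d_1\ge2\theta_1-b_1>2.4$, so $b_1<0.09$ by~\eqref{eq:b}, and $d_1>3$. Then
  $b_1>-0.06$ and $s_0>1.5$.

  It remains to bound $d'_j$. Put $L_j=\frac12(L_j^++L_j^-)$ and
  $R_j=\frac12(R_j^++R_j^-)$. These are equal by~\eqref{eq:log}, and they are
  alternating sums of the numbers
  \begin{equation}\label{eq:h}
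    h_{ij}=\ath e^{-|u_j-s_i|}-\ath e^{-u_j-s_i}
      =\ath\frac{\sinh\min(u_j,s_i)}{\sinh\max(u_j,s_i)}.
  \end{equation}
  Since $h_{j+1,j}\le e^{-d}h_{jj}$, we get
  $$(1-e^{-d})(1-e^{-2d})\,e^{-d'_j}\le(1-e^{-d})h_{jj}\le R_j=L_j\le\ath e^{-d}.$$
  For $d\ge3$ this gives $d'_j>2.9$, and the solution is sparse.
\end{proof}

\subsection{Uniqueness}
Put $a_0=s_0-\log(\kappa^{-1}-1)$, and $a_j=d'_j-d_j$ for $j\ge1$. The
vector $\mathbf a=(a_0,a_1,b_1,a_2,b_2,\dots)$ determines the solution, by
\begin{equation}\label{eq:rec}
  t_1=\log(\kappa^{-1}-1)+a_0,\qquad
  t_{j+1}=k_jt_j-t_{j-1}+a_j-(k_j+2)b_j.
\end{equation}
In particular
\begin{equation}\label{eq:gaps}
  s_0=t_1,\qquad2d_j=t_{j+1}-t_{j-1}-a_j,\qquad2d'_j=t_{j+1}-t_{j-1}+a_j.
\end{equation}
Put $\eta=(1+w_0)\sum_{i\ge1}(-1)^{i-1}w_i/(1+w_i)$. Then~\eqref{eq:kappa}
and~\eqref{eq:log} give a fixed point equation
$\mathbf a=\Phi(\mathbf a)$, namely
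$$a_0=\log\frac{1-\eta/w_0}{1+\eta},\qquad
  a_j=\log\frac{e^{d'_j}R_j}{e^{d_j}L_j},\qquad
  b_j=\frac{L^+_j-L^-_j-R^+_j+R^-_j}2.$$
We allow complex $\mathbf a\in\ell^\infty$ in these formulas, reading
$|u_j-s_i|$ as $u_j-s_i$ for $i<j$ and as $s_i-u_j$ for $i\ge j$.

\begin{prop}\label{prop:unique}
  If $\ell,m\ge6$ and $\kappa\le1/\ell$, or if $\kappa$ is small enough,
  there is only one solution with parameter $\kappa$. It satisfies
  $\|\mathbf a\|_\infty\le0.08$.
\end{prop}
\begin{proof}
  We first show that $\|\Phi(\mathbf a)\|_\infty\le0.08$ whenever
  $\mathbf a$ defines a sparse sequence. The gaps $g$ between consecutive
  terms of $\dots,-s_1,-s_0,s_0,s_1,\dots$ have $|e^{-g}|\le0.01$, except
  for the central one, which has $|e^{-g}|\le0.05$. Also
  $|e^{-2u_j}|\le0.0005$, and $|y^{-1}\ath y-1|\le0.0034$ for $|y|\le0.1$.
  Summing geometric series in~\eqref{eq:h}, we find
  $$|e^{d_j}L_j-1|\le0.055,\qquad|e^{d'_j}R_j-1|\le0.015.$$
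  So the coordinates $a_j$ of $\Phi(\mathbf a)$ with $j\ge1$ are at most
  $0.08$ in modulus. The coordinate $b_j$ is a signed sum of the terms
  $\frac12\log(1-e^{-2|u_j-s_i|})$ and $\frac12\log(1-e^{-2u_j-2s_i})$, and is
  at most $0.02$. Finally $|w_0|\le0.23$ and $|\eta/w_0|\le0.013$, so the
  coordinate $a_0$ is at most $0.02$.

  Next, every $\mathbf a$ with $\|\mathbf a\|_\infty<0.1$ defines a sparse
  sequence. Write $\tau_j=\operatorname{Re}t_j$. If $\ell,m\ge6$,
  then~\eqref{eq:rec} gives $\tau_1>1.5$ and, inductively,
  $\tau_{j+1}\ge4\tau_j-\tau_{j-1}-0.7>\tau_j$. So
  $\tau_{j+1}-\tau_{j-1}\ge5.3$, which suffices by~\eqref{eq:gaps}. If
  $\kappa$ is small, then $\tau_1$ is large. As $k_j/2>2/k_{j-1}$, induction
  on~\eqref{eq:rec} gives $\tau_{j+1}\ge k_j\tau_j/2$ and $\tau_j\ge\tau_1$.
  So $\tau_{j+1}-\tau_{j-1}\ge(1-4/(k_1k_2))\tau_1$ is large too.

  Thus $\Phi$ maps the open ball of radius $0.1$ in $\ell^\infty$ into the
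  closed ball of radius $0.08$. It is holomorphic, being bounded with
  holomorphic coordinates. By the theorem of Clifford Earle and Richard
  Hamilton~\cite{EH}, a holomorphic self-map of a bounded domain in a
  complex Banach space has a unique fixed point if its image lies at
  positive distance from the boundary. By Lemma~\ref{lem:apriori} and the
  first step, every solution gives a fixed point in this ball.
\end{proof}

This completes the proofs of Theorems~\ref{thm:speed}
and~\ref{thm:series}.

\subsection{The surface of genus two}
Let $\ell=m=8$ and $\kappa=1/8$. By Proposition~\ref{prop:unique}
and~\eqref{eq:rec}, we have $1.86<t_1<2.03$, $t_2>10.4$ and $t_3>59.5$. So
$y=p_1^{1/4}$ lies in $[0.12,0.17]$, and $w_2/w_1=e^{t_1-t_3}<e^{-57}$.
For $w_1\le|w|\le1$ we may therefore replace $F$ by
$$F^*(w)=-w\,\frac{(w_0-w)(1-w_1w)}{(1-w_0w)(w_1-w)},$$
with a relative error below $10^{-24}$. With the same precision, we may
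keep only the first factor of $\Pi$. A direct computation gives
$$\frac{1+wF^*}{F^*+w}=\alpha-\beta\omega,\qquad
  \alpha=\frac{1+w_0w_1}{w_0-w_1},\quad\beta=\frac{w_1}{w_0-w_1}.$$
The equations $F(\pm p_1)=y$ and~\eqref{eq:kappa} then read, up to errors
below $10^{-21}$,
$$\alpha=\frac{1-y^8}{y(1-y^6)},\qquad
  \beta=\frac{y^6(1-y^2)}{(1-y^6)(1+y^8)},\qquad\alpha+2\beta=7.$$
As a function of $y$, the sum $\alpha+2\beta$ has derivative below $-30$ on
our interval. Solving, we find
$$y^{-1}=6.999925057670389\dots,\qquad\beta=8.326993727\ldots\times10^{-6}.$$
In the same way $F(q_1)=1$ gives $\alpha-\beta\omega(q_1)=1$.
By~\eqref{eq:omega} and Theorem~\ref{thm:speed},
$$v_{8,8}=\frac{3-2\beta}4\left(\frac{1-y^4}{1+y^4}\right)^2$$
up to an error below $10^{-19}$. We obtain:

\begin{thm}
  The simple random walk on the surface group of genus $2$, with its
  standard generators, has speed $0.74874735077931\dots$
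\end{thm}

\begin{remark}
  The logarithm of the growth rate of $\x_{8,8}$ is $1.9430254\dots$
  Guivarc'h's inequality bounds the asymptotic entropy $h$ by the product
  of this number and the speed, so $h\le1.454836$. The bounds
  in~\cite{GMM} are $1.452903618\le h\le1.456041598$.
\end{remark}

\begin{remark}
  Three questions remain open. Section~\ref{sec:wind} does not use the
  parity of $m$, but Section~\ref{sec:speed} does, and we have no formula
  for the speed when $m$ is odd. For $\ell\le5$ or $m=4$, uniqueness is
  proved only for small $\kappa$. Finally, the formula does not tell us
  whether $v_{\ell,m}$ is an algebraic number.
\end{remark}

\end{document}
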